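\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conn}{Conn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
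\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Hod}{\mathcal{M}_{\rm Hod}}
\newcommand{\dR}{\mathcal{M}_{\rm dR}}
\newcommand{\Th}{\mu_{\rm Th}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Counting flat ${\rm SL}(2,\R)$-connections]{Counting irreducible flat ${\rm SL}(2,\R)$-connections on a given holomorphic bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that over every compact Riemann surface of genus $g\geq 2$ the trivial holomorphic bundle of rank two has irreducible holomorphic connections with ${\rm SL}(2,\R)$--monodromy of every possible Euler number, and we count them. The number of those of size at most $R$ is asymptotic to a positive multiple of $R^{6g-6}$, and their Euler numbers follow a binomial law. The same holds for every holomorphic ${\rm SL}(2,\C)$--bundle that has an irreducible holomorphic connection.
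\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected Riemann surface of genus $g\geq 2$, with fundamental group $\Pi$. A homomorphism $\rho\colon\Pi\to\SL(2,\C)$ defines a holomorphic vector bundle $E_\rho$ of rank two with trivial determinant, together with a holomorphic connection on it. By the Riemann--Hilbert correspondence, all holomorphic $\SL(2,\C)$--connections arise in this way. The correspondence is transcendental, and it is difficult to decide which monodromies occur on a given bundle.

Two questions of this kind concern real monodromy. Calsamiglia, Deroin, Heu and Loray \cite{CDHL}, motivated by a problem of Ghys on curves in compact quotients of $\SL(2,\C)$, asked whether the trivial bundle can have an irreducible connection with real monodromy. An older question, which Katz \cite[pp.~555--556]{Ka} attributes to Bers, asks which bundles over a given $\Sigma$ have a connection with Fuchsian monodromy.

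Biswas, Dumitrescu and Heller \cite{BDH} answered the first question by constructing such a connection over certain cyclic coverings of the square torus. In \cite{BDHH1} one hyperelliptic surface is found in each genus over which the trivial bundle has infinitely many Fuchsian connections, and \cite{BDHH2} treats one-parameter families of symmetric surfaces. Lin and Markovi\'c \cite{LM} proved that each discrete faithful representation occurs on the trivial bundle over a dense set of Riemann surfaces. In all these results the surface is chosen to suit the connection. Over an arbitrary $\Sigma$, the classical case is the bundle underlying the projective structures. There the real points are isolated by a theorem of Faltings \cite{Fa}, and the Fuchsian ones are indexed by multicurves, by the work of Goldman \cite{Go1} and Tanigawa \cite{Ta}.

Our main result (Theorem \ref{Main}) counts the real connections for every surface, every bundle and every Euler number. Fix a finite set $S\subset\Pi\setminus\{1\}$ whose trace functions generate the coordinate ring of the character variety, for example the nontrivial words of length at most three in a set of generators. Put
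\[
\|\rho\|=\max_{\gamma\in S}\log^+|\tr\rho(\gamma)|,\qquad
v_S=\Th\{F\in\MF\mid i(F,\gamma)\leq 1\text{ for all }\gamma\in S\},
\]
where $\Th$ is the Thurston measure on the space of measured foliations. Let $N_e(E,R)$ be the number of $\SL(2,\R)$--conjugacy classes of irreducible homomorphisms $\rho\colon\Pi\to\SL(2,\R)$ with Euler number $e$, with $E_\rho\cong E$ and with $\|\rho\|\leq R$. Irreducibility is always meant over $\C$. This number vanishes unless $E$ has an irreducible holomorphic $\SL(2,\C)$--connection and $|e|\leq g-1$. We prove that under these two conditions
\begin{equation}\label{law}
N_e(E,R)\ \sim\ \delta(E)\binom{4g-4}{2g-2+2e}\,v_S\left(\frac R\pi\right)^{6g-6}\qquad (R\to\infty),
\end{equation}
where $\delta(E)$ is a positive integer. For the trivial bundle over a general surface,
\begin{equation}\label{catalan}
\delta(\cO_\Sigma^{\oplus2})=\frac{2^{g-2}}{g-1}\binom{2g-4}{g-2}.
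\end{equation}
In particular, the theorem of \cite{BDH} holds over every $\Sigma$, with any prescribed Euler number. The proportions of the Euler numbers depend only on the genus; in genus two they are $1:6:1$. The case $e=g-1$ contains the answer to the question of Bers.

The proof makes rigorous a quantization rule of the kind predicted by Gaiotto and Witten \cite[\S5.2]{GW}. The binomial coefficients in \eqref{law} are those which count the real points of a smooth Hitchin fiber \cite{Sc}, although we do not use this fact. As in \cite{BDHH1,LM}, the growth of traces is obtained by WKB analysis.

Section \ref{sec:prem} recalls what we need on real representations, foliations and moduli spaces. In Section \ref{sec:fixed} we show that the connections on $E$ form a closed affine variety, which at infinity covers the space of quadratic differentials $\delta(E)$ times. Section \ref{sec:wkb} contains the WKB estimates. In Section \ref{sec:real} we recognize real monodromy from $6g-6$ traces in generic directions, and we show by pluripotential theory that the other directions are negligible. The count is made in Section \ref{sec:main}.

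\section{Preliminaries}\label{sec:prem}

Throughout, $n=3g-3$, and $B=H^0(\Sigma,K_\Sigma^2)\cong\C^n$ carries a Hermitian inner product. Rank two bundles have trivialized determinant, and connections on them induce the trivial connection on the determinant.

\subsection{Real representations}\label{ss:euler}

The Euler number $e(\rho)$ of $\rho\colon\Pi\to\SL(2,\R)$ is that of the associated oriented plane bundle. By Schur's lemma, if $\rho$ is irreducible, then exactly two $\SL(2,\R)$--conjugacy classes have the character of $\rho$. They are exchanged by $\diag(1,-1)$ and have opposite Euler numbers.

We use the following facts; see \cite{Go2}. One has $|e(\rho)|\leq g-1$, with equality exactly for the Fuchsian representations. If $\rho$ is hyperbolic on the curves of a pants decomposition, then $2e(\rho)$ is the sum of the relative Euler numbers of the pairs of pants. The relative Euler number of a pair of pants lies in $\{-1,0,1\}$, is locally constant, and changes sign under conjugation by $\diag(1,-1)$. It is nonzero if and only if the product of the three boundary traces is negative.

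\subsection{Measured foliations}\label{ss:mf}

We refer to \cite{FLP,PH}. For $F\in\MF$ and $\gamma\in\Pi$, the number $i(F,\gamma)$ is the infimum of the transverse measure over the free homotopy class of $\gamma$. A closed curve transverse to $F$ attains the infimum.

A pants decomposition $c_1,\dots,c_n$ gives Dehn--Thurston coordinates $(m,\theta)\in\R_{\geq0}^n\times\R^n$, where $m_k=i(F,c_k)$. For $\theta\geq0$ the point $(0,\theta)$ is the weighted multicurve $\sum\theta_kc_k$. The intersection number with a simple closed curve is continuous, and linear on each of finitely many polyhedral cones. The integral multicurves are the integer points for which the sum of the $m_k$ around each pair of pants is even. We normalize $\Th$ by counting integral multicurves, so that
\begin{equation}\label{thurston}
\Th=2^{3-2g}\,dm\,d\theta .
\end{equation}
The mapping class group preserves $\Th$, and all its orbits in the projectivization of $\MF$ are dense. Almost every foliation has only three-pronged singularities and no saddle connection.

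For $q\in B$ let $F_q$ be the vertical foliation, with measure $|\re\sqrt q|$. The map $q\mapsto F_q$ is a homeomorphism from $B$ to $\MF$ \cite{HM}. For a smooth closed curve $\gamma$ put
\[
w_q(\gamma)=\int_\gamma|\re\sqrt q|.
\]
We call $\gamma$ \emph{$q$--transverse} if $\re\sqrt q(\gamma')$ never vanishes. This is an open condition on $q$. Taking the root with $\re\sqrt q(\gamma')>0$, we obtain a local holomorphic function $Z_\gamma$ on $B$:
\begin{equation}\label{period}
Z_\gamma(q)=\int_\gamma\sqrt q,\qquad \re Z_\gamma(q)=w_q(\gamma)=i(F_q,\gamma).
\end{equation}
We call $q$ \emph{generic} if it has simple zeros and no vertical saddle connection.

\begin{lemma}\label{transverse}
If $q$ is generic, then every nontrivial free homotopy class contains a $q$--transverse curve.
\end{lemma}

\begin{proof}
Take a closed geodesic of the metric $|q|$ in the class. If it avoids the zeros, then it is not vertical, because a maximal vertical cylinder is bounded by vertical saddle connections. Otherwise it is a chain of nonvertical saddle connections meeting at angles at least $\pi$. At a zero, the vertical prongs bound three sectors of angle $\pi$, and the incoming and outgoing segments lie in different sectors. A primitive of $\sqrt q$ maps these two sectors, with the prong between them, onto a disc slit along a vertical radius. In this slit disc, replace the corner by a smooth arc whose real part has nonzero derivative.
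\end{proof}

A subset of $B$ is called \emph{thin} if it lies in a countable union of zero sets of nonzero real analytic functions defined on balls. The nongeneric differentials form a thin set. Indeed, those with a multiple zero lie in an algebraic hypersurface. Near any other differential, a vertical saddle connection forces $\re Z=0$ for one of countably many nonzero periods $Z$, and $\re Z\not\equiv0$ because $Z(t^2q)=tZ(q)$ for complex $t$ near $1$.

\subsection{The moduli space of $\lambda$--connections}\label{ss:hodge}

A $\lambda$--connection on a bundle $V$ is a linear map $D\colon V\to V\otimes K_\Sigma$ with $D(fs)=fDs+\lambda s\otimes df$, inducing $\lambda d$ on the determinant. It is semistable if it preserves no line subbundle of positive degree. For $\lambda\neq0$, its monodromy is that of $\lambda^{-1}D$. We use the following results of Simpson; see \cite[I, \S4, and II, \S\S6--7]{Si1} and \cite[\S\S4, 11]{Si2}.
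\begin{enumerate}
\item Semistable $\lambda$--connections, with $\lambda\in\C$ variable and with a frame at the base point, have a fine moduli scheme $\cR$. It has a quasiprojective good quotient $\Hod=\cR\git\SL(2,\C)$. The same holds for semistable bundles without a connection.
\item The group $\C^*$ acts by scaling $D$, and $\{\lambda\neq0\}=\C^*\times\dR$, where $\dR=\{\lambda=1\}$ is biholomorphic to the character variety.
\item On the subscheme $\{\lambda=0\}$ of $\Hod$, the Hitchin map $h=-\det D$ is a proper morphism to $B$.
\item The geometric quotient of $\Hod\setminus h^{-1}(0)$ by $\C^*$ exists and is compact. So some compact set $K_0\subset\Hod\setminus h^{-1}(0)$ meets all the orbits in this open set.
\end{enumerate}
As for any good quotient, each compact subset of $\Hod$ lies in the image of a compact subset of $\cR$ \cite{Ne}. We write $t_\gamma$ for the trace of the monodromy along $\gamma$. A point with $\lambda\neq0$ is called \emph{real} if all the $t_\gamma$ are real there. The function $\|\cdot\|$ is continuous and proper on $\dR$.

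\section{Flat connections on a fixed holomorphic bundle}\label{sec:fixed}

From now on, $E$ is a bundle that has an irreducible holomorphic connection. Let $\Conn(E)$ be the affine space of its holomorphic connections, and let $\Lambda\subset\dR$ be the closure of its image. By Riemann--Roch, $\dim\Conn(E)=n+\dim\Aut(E)$, where automorphisms have determinant one. The irreducible connections form a Zariski open subset. On it, the fibers of the map to $\dR$ are the orbits of $\Aut(E)$, with stabilizer $\pm1$. Hence $\Lambda$ is irreducible of dimension $n$.

\subsection{Limits of connections}

For stable $E$, the image of $\Conn(E)$ is closed by the case of Simpson's closedness conjecture proved by Dimakis and Schulz \cite{DS}; see \cite{Hu} for higher rank. We need a statement for all $E$.

\begin{lemma}\label{limit}
Let $\Delta$ be a disc, and let $\cE$ be a holomorphic bundle on $\Sigma\times\Delta$ with a relative holomorphic connection $\nabla$ along $\Sigma$. Suppose that $\cE_s\cong E$ for $s\neq0$. If $E$ is semistable, then so is $\cE_0$. If $E$ is not semistable, then $\cE_0\cong E$.
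\end{lemma}

\begin{proof}
The direct image of $\Hom(E,\cE)$ on $\Delta$ is coherent and commutes with base change away from $0$. After shrinking $\Delta$, we thus have a homomorphism $E\to\cE$ which is invertible for $s\neq0$. Its determinant depends only on $s$. After the base change $s\mapsto s^2$, division by a square root of the determinant gives an isomorphism $G$ of determinant one over $\Sigma\times\Delta^*$, meromorphic at $s=0$. Use $G$ to glue $\cE$ to the constant family $E$ over $\C P^1\setminus\{0\}$. This gives a bundle $\cF$ on $\Sigma\times\C P^1$ with trivial determinant.

We claim that $c_2(\cF)=0$. Let $A^0$ be the pullback to $\Sigma\times(\C P^1\setminus\{0\})$ of a holomorphic connection on $E$. Extend $\nabla$ to a smooth connection $A^1$ on $\cE$ compatible with the holomorphic structure. Over $\Delta^*$ we have $A^1=A^0+\phi+\beta\,ds$, where $\phi$ is a holomorphic section of $\End(\cF)\otimes K_\Sigma$. Take cut-off functions $\chi_1,\chi_2$ on $\Delta$, with $\chi_2=1$ near $0$ and $\chi_1=1$ near the support of $\chi_2$. Then $A^0+\chi_1\phi+\chi_2\beta\,ds$ extends to a smooth connection on $\cF$. Its curvature has no $(0,2)$--part, and for $s\neq0$ its $(1,1)$--part is
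\[
\overline\partial\chi_1\wedge\phi+\overline\partial(\chi_2\beta)\wedge ds .
\]
The two terms have disjoint supports, and each has square zero. The claim follows by Chern--Weil theory.

Suppose that $E$ is semistable. By a theorem of Raynaud \cite{Ra}, there is a line bundle $N$ of degree $g-1$ such that $E\otimes N$ has no cohomology. So the direct image of $\cF\otimes N$ on $\C P^1$ is zero, and the first higher direct image is a torsion sheaf of length $-\chi(\cF\otimes N)=c_2(\cF)=0$. Therefore $\cE_0\otimes N$ has no cohomology, and $\cE_0$ has no line subbundle of positive degree.

Suppose now that $L\subset E$ has degree $d>0$. For a unique integer $m$, the map $\iota=s^mG|_L$ is holomorphic and not identically zero at $s=0$. It defines a homomorphism $L\boxtimes\cO(-m)\to\cF$ with finitely many zeros. Their number, with multiplicities, is
\[
c_2\bigl(\cF\otimes(L^{-1}\boxtimes\cO(m))\bigr)=-2dm .
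\]
Let $c_s\in H^0(K_\Sigma L^{-2})$ be the second fundamental form of $L$ for $G^*\nabla_s$. The second fundamental forms of $L$ for all elements of $\Conn(E)$ form an affine subspace $C$, and $0\notin C$ because $d\neq0$. So $c_s$ is bounded away from zero. Since $s^{2m}c_s=\iota\wedge\nabla\iota$ is holomorphic in $s$, we get $m\geq0$. Hence $m=0$ and $\iota$ has no zero. Thus $\cF$ is a family of extensions of $L^{-1}$ by $L$. The extension class is a holomorphic map $\C P^1\to H^1(L^2)$, so it is constant.
\end{proof}

\begin{proposition}\label{affine}
The variety $\Lambda$ is affine.
\end{proposition}

\begin{proof}
The framed connections whose bundle is isomorphic to $E$ form a constructible subset of $\cR$. Let $Y$ be its reduced closure, so that $\Lambda=Y\git\SL(2,\C)$. Every point of $Y$ is the central fiber of a family as in Lemma \ref{limit}.

Suppose that $E$ is semistable. Then $Y$ lies in the scheme $\cR'$ of framed connections on semistable bundles. The forgetful morphism from $\cR'$ to the scheme of framed semistable bundles is affine. Indeed, a connection is a splitting of the Atiyah sequence, and the sections of a family of vector bundles on $\Sigma$ are represented by a scheme affine over the base. Good quotient maps are also affine. So the fibers of $\cR'$ over the moduli space of semistable bundles are affine. As $Y$ is closed in the fiber over $[E]$, both $Y$ and $\Lambda$ are affine.

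Suppose that $E$ is not semistable, and let $L$ and $C$ be as above. The subbundle $L$ is not a direct summand, since it has no holomorphic connection. Hence the automorphisms of $E$ are the maps $\pm(1+u)$ with $u\in H^0(L^2)$. Choose an affine section $c\mapsto\nabla^c$ of $\Conn(E)\to C$. If $\nabla$ lies over $c$, then $\nabla-\nabla^c$ preserves $L$ and acts on it by a form $a(\nabla)\in H^0(K_\Sigma)$. Conjugation by $1+u$ fixes $c$ and adds $uc$ to $a(\nabla)$. The subspaces $c\,H^0(L^2)\subset H^0(K_\Sigma)$ form a vector subbundle over the affine space $C$. Choose a complementary subbundle, and let $T\subset\Conn(E)$ be the closed subvariety on which $a(\nabla)$ lies in it. The action then gives an isomorphism $H^0(L^2)\times T\cong\Conn(E)$.

By Lemma \ref{limit}, all the bundles parametrized by $Y$ are isomorphic to $E$. By Grauert's base change theorem, the family of bundles is then Zariski locally trivial over $Y$. The resulting local morphisms $Y\to\Conn(E)\to T$ glue to an invariant morphism, which induces an inverse of $T\to\Lambda$. So $\Lambda\cong T$ is affine.
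\end{proof}

\subsection{The degree at infinity}

Let $W$ be the reduced closure of $\C^*\times\Lambda$ in $\Hod$. Its fiber $W_\lambda$ is a copy of $\Lambda$ for $\lambda\neq0$. The scheme $W_0$ is nonempty, by Section \ref{ss:hodge}(4) and the noncompactness of $\Lambda$, and it has pure dimension $n$.

\begin{definition}
The integer $\delta(E)\geq0$ is defined by the equality of cycles $h_*[W_0]=\delta(E)[B]$.
\end{definition}

The Higgs fields on $E$ itself need not dominate $B$. For example, they do not when $E$ is trivial and $\Sigma$ is hyperelliptic with $g\geq3$. The next proposition shows that another component of $W_0$ then does.

\begin{proposition}\label{positive}
We have $\delta(E)\geq1$.
\end{proposition}

\begin{proof}
Let $A_k$ and $N_k$ be the spaces of regular functions of weight $k$ on $W$ and on the scheme $W_0$. We have exact sequences
\[
0\longrightarrow A_{k-1}\stackrel{\lambda}{\longrightarrow}A_k\longrightarrow N_k .
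\]
Since $h$ is proper, $\bigoplus N_k$ is a finitely generated graded $\C[B]$--module, supported on the closed set $h(W_0)$. For $k\ll0$ we have $N_k=0$, so the elements of $A_k$ are divisible by all powers of $\lambda$, and $A_k=0$. If $h(W_0)\neq B$, it follows that
\[
\dim A_k\leq\sum_{j\leq k}\dim N_j=O(k^{n-1}).
\]
By Proposition \ref{affine}, there are algebraically independent regular functions $f_1,\dots,f_n$ on $\Lambda$. Regard them as invariant functions on $W\setminus W_0$, and choose $a>0$ with $\lambda^af_j\in A_a$ for all $j$. Then $A_{ak}$ contains $\lambda^{ak}$ times every polynomial of degree at most $k$ in the $f_j$. So $\dim A_{ak}\geq k^n/n!$, a contradiction.
\end{proof}

\begin{lemma}\label{sheets}
There is a nonempty Zariski open set $B^\circ\subset B$ with the following property. For $q_0\in B^\circ$ there are a ball $U$ around $q_0$ and a neighborhood $V$ of $W_0\cap h^{-1}(q_0)$ in $W$ such that, for small $\lambda>0$, the set $V\cap W_\lambda$ is the disjoint union of the images of $\delta(E)$ injective holomorphic maps $s_\lambda\colon U\to W_\lambda$. As $\lambda\to0$, each of them converges uniformly to a section of $h$. Their images consist of points of $\Lambda$ given by irreducible connections on $E$.
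\end{lemma}

\begin{proof}
Choose a closed subvariety $\Lambda'\neq\Lambda$ containing the singular points of $\Lambda$ and the points not given by irreducible connections on $E$. Let $\widetilde W$ be the normalization of $W$, and let $D$ be the reduced divisor $\{\lambda=0\}$ in it. Consider the following closed subsets of $D$: the components that do not dominate $B$; the singular points of $D$ or $\widetilde W$; the closure of the critical locus of $h$; and the intersection of $D$ with the closure of the preimage of $\C^*\times\Lambda'$. None of them dominates $B$. Let $B^\circ$ be the complement of their images.

There are finitely many points of $D$ over $q_0\in B^\circ$. Near each of them $\widetilde W$ has coordinates $(\tau,q)$ in which $\lambda=\tau^m$ and $q$ extends $h$. The sum of the exponents $m$ is $\delta(E)$. Take for $V$ the image of the union of these charts, and for the $s_\lambda$ the maps $q\mapsto(\tau,q)$ with $\tau^m=\lambda$.
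\end{proof}

\section{Flat connections with large monodromy}\label{sec:wkb}

Representations are compared through their values on fixed generators of $\Pi$. The first lemma is a version of the WKB estimate in Mochizuki's appendix to \cite{BDHH1} which allows the representation to be perturbed.

\begin{lemma}\label{wkb}
For each compact set $K\subset\cR$ there is $A>0$ with the following property. Let $r_j\in K$ converge to $r$, where $\lambda_j=\lambda(r_j)>0$ and $\lambda(r)=0$, and put $q=h(r)$. Let $\rho_j\colon\Pi\to\SL(2,\C)$ be homomorphisms within distance $\exp(-A/\lambda_j)$ of the monodromy of $r_j$. Then every smooth closed curve $\gamma$ satisfies
\[
\limsup_j\lambda_j\log|\tr\rho_j(\gamma)|\leq w_q(\gamma).
\]
If $\gamma$ is $q$--transverse, then the limit exists and equals $w_q(\gamma)$.
\end{lemma}

\begin{proof}
Fix a Hermitian metric on the universal bundle. By Gronwall's inequality, parallel transport along paths of bounded length has norm at most $\exp(C/|\lambda|)$ over $K$. Take a finite good cover $(U_\alpha)$ of $\Sigma$, a partition of unity $(\chi_\alpha)$, and paths from the base point to the $U_\alpha$. Transporting the frame of $r_j$ gives flat frames over the $U_\alpha$, whose transition matrices $g_{\alpha\beta}$ are the monodromies of fixed elements of $\Pi$. Let $g'_{\alpha\beta}$ be the values of $\rho_j$ on the same elements, and put
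\[
k_\alpha=\sum_\beta\chi_\beta\,g_{\alpha\beta}\,g'_{\beta\alpha}.
\]
Then $k_\alpha=g_{\alpha\beta}k_\beta g'_{\beta\alpha}$. Both $k_\alpha-{\rm Id}$ and $dk_\alpha$ are $O(\exp((C'-A)/\lambda_j))$, where $C'$ depends only on $K$. So for large $A$, the $k_\alpha$ identify $\rho_j$ with the monodromy of a smooth flat connection which differs from that of $r_j$ by a term tending uniformly to zero.

In smooth frames along $\gamma$ that converge with $j$, the transport equation for this connection therefore reads
\[
\lambda_jv'=(\Phi(t)+o(1))v .
\]
Here $\Phi$ is periodic, with eigenvalues $\pm\mu(t)=\pm\sqrt q(\gamma'(t))$. Given $\eta>0$, there is a smooth periodic Hermitian metric for which $\re\langle\Phi v,v\rangle\leq(|\re\mu|+\eta)|v|^2$. Indeed, such metrics exist locally, and the condition is convex. Gronwall's inequality now gives the upper bound.

If $\gamma$ is $q$--transverse, we may assume that $\Phi=\diag(\mu,-\mu)$ with $\re\mu>0$. For large $j$ the cone $|v_2|\leq|v_1|$ is invariant in forward time, since on its boundary $|v_1|$ increases and $|v_2|$ decreases. In the cone, $\lambda_j(\log|v_1|)'=\re\mu+o(1)$. The cone defines a closed disc in $\C P^1$, so the monodromy has an eigenvector in it. The eigenvalue has modulus $\exp((w_q(\gamma)+o(1))/\lambda_j)$, and the other eigenvalue is its inverse.
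\end{proof}

The next lemma is due to Lin and Markovi\'c \cite[\S5]{LM}. We include a proof.

\begin{lemma}\label{curve}
If $q\neq q'$ and $\int|q|\geq\int|q'|$, then there is a $q$--transverse closed curve $\gamma$ with $w_{q'}(\gamma)<w_q(\gamma)$.
\end{lemma}

\begin{proof}
Put $f=|\re\sqrt{q'/q}|$. By the Cauchy--Schwarz inequality, $\int f|q|\leq\int|q|$, and equality would force $q'=q$. The horizontal flow on the orientation double cover of $q$ is defined almost everywhere and preserves area. By the theorems of Birkhoff and Poincar\'e, it has a recurrent trajectory, avoiding the zeros, along which $f$ has average $c<1$. Follow it for a long time $T$ until it returns very close to its initial point, and bend a short final piece so that it closes smoothly. The projected curve is $q$--transverse, with $w_q=T+O(1)$ and $w_{q'}=cT+o(T)$.
\end{proof}

\begin{lemma}\label{size}
Let $K\subset\Hod$ be compact. For $y\in\dR$ and $\lambda\in\C^*$ with $\lambda\cdot y\in K$, the quantity $|\lambda|(1+\|y\|)$ is bounded above. If $K$ is disjoint from $h^{-1}(0)$, it is also bounded away from zero. Consequently, for each $\epsilon>0$ the points
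\begin{equation}\label{shell}
R^{-1}\cdot y,\qquad y\in\Lambda,\quad R\geq1,\quad \epsilon R\leq\|y\|\leq R,
\end{equation}
lie in a compact subset of $W$.
\end{lemma}

\begin{proof}
We may assume that $K$ is invariant under the unit circle and that $\lambda>0$. The upper bound is Gronwall's inequality. If the lower bound fails, then some sequence $\lambda_j\cdot y_j$ converges to a point with $\lambda=0$ and $h\neq0$, while $\lambda_j\|y_j\|\to0$. By Lemma \ref{curve} with $q'=0$ and Lemma \ref{wkb}, some $t_\gamma(y_j)$ grows exponentially in $1/\lambda_j$ along a subsequence. This is impossible, because $t_\gamma$ is a polynomial in the traces of the elements of $S$. The last assertion follows by applying both bounds to $K_0$.
\end{proof}

In the following proposition, it is important that $A$ does not depend on the distance between $h(z)$ and $h(z')$.

\begin{proposition}\label{separate}
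For each compact set $K\subset\Hod$ there is $A>0$ with the following property. Let $z_j,z_j'\in K$ converge to $z,z'$, where $\lambda(z_j)=\lambda(z'_j)=\lambda_j>0$ tends to zero. If
\[
|t_\gamma(z_j)-\overline{t_\gamma(z'_j)}|\leq\exp(-A/\lambda_j)\qquad\text{for all }\gamma\in S,
\]
then $h(z)=h(z')$.
\end{proposition}

\begin{proof}
After passing to a subsequence, lift $z_j,z'_j$ to convergent sequences in a compact subset of $\cR$ depending only on $K$. Their monodromies have norm at most $\exp(C/\lambda_j)$. The pairs of representations $(\rho,\rho')$ such that $\rho$ and $\overline{\rho'}$ have the same character form a real algebraic set $X$. It is the zero set of the polynomial $Q$ obtained by adding the squared moduli of the equations of $\Hom(\Pi,\SL(2,\C))^2$ and of the functions $\tr\rho(\gamma)-\overline{\tr\rho'(\gamma)}$, $\gamma\in S$. H\"ormander's inequality \cite{Ho} gives positive constants $a,b,c$ such that
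\[
Q(x)\geq c\,(1+|x|)^{-a}\operatorname{dist}(x,X)^b\qquad\text{for all }x.
\]
So if $A$ is large, there are pairs $(\rho_j,\rho_j')\in X$ close enough to the two monodromies for Lemma \ref{wkb} to apply to both. We have $|\tr\rho_j(\gamma)|=|\tr\rho'_j(\gamma)|$ for all $\gamma$. By Lemmas \ref{wkb} and \ref{curve}, this forces $h(z)=h(z')$.
\end{proof}

\section{Flat connections with real traces}\label{sec:real}

\subsection{A criterion for real monodromy}

Take standard generators $a_j,b_j$ of $\Pi$, with $\prod_j a_jb_ja_j^{-1}b_j^{-1}=1$, and put
\[
x_{2j-1}=a_j,\qquad x_{2j}=b_ja_j^{-1}b_j^{-1},\qquad y_k=x_1\cdots x_k,\qquad d_k=x_kx_{k+1}.
\]
The $x_k$ are the boundary loops of the sphere with $2g$ holes obtained by cutting $\Sigma$ along the $a_j$. Consider the two sets of $n$ simple closed curves
\[
\cP=\{a_1,\dots,a_g,\,y_2,\dots,y_{2g-2}\},\qquad \cQ=\{b_1,\dots,b_g,\,d_2,\dots,d_{2g-2}\}.
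\]
The first is a pants decomposition. Its pairs of pants $P_k$, $2\leq k\leq2g-1$, have boundary curves $y_{k-1},x_k,y_k$. For the curves in these sets,
\begin{equation}\label{inter}
i(b_j,a_l)=\delta_{jl},\qquad i(d_k,a_l)=0,\qquad i(d_k,y_l)=2\delta_{kl}.
\end{equation}

\begin{definition}
A character is \emph{admissible} if, with $M=\max_{\gamma\in\cP}|t_\gamma|$:
\begin{enumerate}
\item the boundary traces $x,y,z$ of each $P_k$ have modulus greater than $3$ and satisfy $|xyz|>|x|^2+|y|^2+|z|^2$;
\item $|t_{b_j}|>|t_{d_k}|>20M^2$ for all $b_j,d_k\in\cQ$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{criterion}
Let $\mathcal A$ be a connected set of admissible characters. If a character in $\mathcal A$ is real on $\cP\cup\cQ$, then it is the character of an irreducible representation into $\SL(2,\R)$. The two real conjugacy classes have Euler numbers $\pm e(\varepsilon)$, where $\varepsilon\in\{\pm1\}^{\cP\cup\cQ}$ is the vector of signs of these traces, and $\varepsilon\mapsto e(\varepsilon)$ is a function, depending only on $\mathcal A$, such that
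\begin{equation}\label{binomial}
\sum_\varepsilon\bigl(X^{e(\varepsilon)}+X^{-e(\varepsilon)}\bigr)=2^{2g}\sum_{|e|\leq g-1}\binom{4g-4}{2g-2+2e}X^e .
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho$ be admissible and $2\leq k\leq2g-2$. After conjugation,
\begin{equation}\label{normal}
\rho(y_k)=\begin{pmatrix}\mu&0\\0&\mu^{-1}\end{pmatrix},\qquad
\rho(x_k)=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
\rho(x_{k+1})=\begin{pmatrix}a'&b'\\c'&d'\end{pmatrix},
\end{equation}
with $|\mu|>2$. The numbers $a+d$, $\mu^{-1}a+\mu d$, $a'+d'$ and $\mu a'+\mu^{-1}d'$ are the traces of $x_k,y_{k-1},x_{k+1},y_{k+1}$. Solving these linear equations gives $|a|,|d|,|a'|,|d'|\leq2M$, and hence $|bc|,|b'c'|\leq5M^2$. Put $u=bc'$ and $v=cb'$. Since $t_{d_k}=aa'+dd'+u+v$, we get
\begin{equation}\label{uv}
|u+v|>12M^2,\qquad |aa'+dd'|\leq8M^2,\qquad 2|uv|^{1/2}\leq10M^2 .
\end{equation}
In particular $|u|\neq|v|$. As $u$ and $v$ are continuous functions of the character, the same one is the larger throughout $\mathcal A$.

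Now suppose that the traces on $\cP\cup\cQ$ are real. Condition (1) gives $x^2+y^2+z^2-xyz\neq4$, so $\rho$ is irreducible on each $P_k$. On $P_2$ it has real traces and a hyperbolic element, so we may assume that $\rho(x_1),\rho(x_2)$ are real. Suppose that $\rho(x_1),\dots,\rho(x_k)$ are real. Then \eqref{normal} is reached by a real conjugation, and $b,c$ are real and nonzero. The numbers $a',d'$ are real by the linear equations, and so $uv$ and $u+v$ are real. By \eqref{uv}, $u$ and $v$ are real, and hence so are $b'$ and $c'$. By induction and the relation $x_1\cdots x_{2g}=1$, all the $\rho(x_k)$ are real.

Next, diagonalize $\rho(a_j)=\diag(\mu,\mu^{-1})$ over $\R$. Hyperbolic elements of $\SL(2,\R)$ with the same trace are conjugate. Since $\rho(x_{2j})$ is real, we get $\rho(b_j)=B_0\diag(s,s^{-1})$ with $B_0\in\SL(2,\R)$ and $s\in\C^*$. Let $p,p'$ be the diagonal entries of $\rho(b_j)$. Then
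\[
t_{x_{2j-1}x_{2j}}=2-(pp'-1)(\mu-\mu^{-1})^2 .
\]
The curve $x_{2j-1}x_{2j}$ is $y_2$, $d_{2j-1}$ or $y_{2g-2}^{-1}$, so $4|pp'|\leq4+\frac45(|t_{b_j}|+2)<t_{b_j}^2$. As $pp'$ and $p+p'=t_{b_j}$ are real, $p$ and $p'$ are real. They are not both zero, so $s$ is real. Thus $\rho$ takes values in $\SL(2,\R)$.

It remains to find the Euler number. For $2\leq k\leq2g-1$, let $\sigma_k$ be the sign of the lower left entry of $\rho(x_k)$ in a positively oriented eigenbasis of $\rho(y_k)$ whose first vector is expanded. Define $\sigma_k'$ in the same way with $y_{k-1}$ in place of $y_k$, and let $e_k$ be the relative Euler number of $P_k$. The quantities $\sigma_k\sigma_k'$ and $\kappa_k=\sigma_ke_k$, and the sign of the product of the off-diagonal entries of $\rho(x_k)$ in either basis, are locally constant and invariant under ${\rm GL}(2,\R)$. So they are locally constant functions of the three boundary traces of $P_k$. For fixed signs, condition (1) defines a convex set in the coordinates $\log|x|,\log|y|,\log|z|$. Hence these quantities depend only on $\varepsilon|_\cP$.

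By \eqref{uv}, the sign of $t_{d_k}$ is that of the larger of $u,v$ in modulus. Moreover
\[
\sgn u=\sgn(bc)\,\sigma_k\sigma'_{k+1},\qquad \sgn v=\sgn(b'c')\,\sigma_k\sigma'_{k+1}.
\]
Therefore $\varepsilon(d_k)=\eta_k\sigma_k\sigma_{k+1}$, where $\eta_k=\pm1$ depends only on $\mathcal A$ and $\varepsilon|_\cP$. So $\varepsilon$ determines $\sigma=(\sigma_k)$ up to a common sign, and with it $2e=\sum\kappa_k\sigma_k$ up to sign. We take these formulas as the definition of $\pm e(\varepsilon)$ for every $\varepsilon$.

We have $\kappa_k\neq0$ exactly on the set $J$ of pairs of pants whose three boundary signs have product $-1$. The dual graph of $\cP$ is connected, with $2g-2$ vertices and $3g-3$ edges. So, as $\varepsilon|_\cP$ varies, $J$ runs $2^g$ times through all subsets of even cardinality. The signs of the $b_j$ give another factor $2^g$, and the signs of the $d_k$, with the common sign, give each $\sigma$ once. With $X=\xi^2$, the left side of \eqref{binomial} is thus
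\[
2^{2g}\sum_{|J|\ \rm even}(\xi+\xi^{-1})^{|J|}\,2^{2g-2-|J|}.
\]
The sum is the even part of $(\xi+2+\xi^{-1})^{2g-2}=\xi^{2-2g}(1+\xi)^{4g-4}$. This proves \eqref{binomial}.
\end{proof}

\begin{lemma}\label{chart}
For each nonzero $F\in\MF$, the standard generators can be chosen so that the functions $\ell_\gamma=i(\cdot,\gamma)$ have the following properties on a neighborhood of $F$.
\begin{enumerate}
\item On the boundary curves of each $P_k$ they are positive and satisfy the strict triangle inequalities. Moreover $\ell_{b_j}>\ell_{d_k}>2\max_\cP\ell_\gamma$ for all $b_j,d_k\in\cQ$.
\item The map $\ell=(\ell_\gamma)_{\gamma\in\cP\cup\cQ}$ is an open embedding into $\R^{2n}$, and Lebesgue measure pulls back to $2^{4g-6}\Th$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are invariant under scaling, and the projective orbits of the mapping class group are dense. So it is enough to find one nonempty open set on which they hold, for fixed generators.

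Use the Dehn--Thurston coordinates of $\cP$. Divide the cone where $\theta\geq0$ and $m$ satisfies the weak triangle inequalities into finitely many closed polyhedral cones of dimension $2n$ on which $\ell$ is linear. One of them contains a nonempty open part of the face $m=0$ on which $\theta_{a_j}>2\theta_{y_k}>0$ for all $j,k$. By \eqref{inter}, on this part $\ell_{b_j}\geq\theta_{a_j}$ and $\ell_{d_k}=2\theta_{y_k}$. So (1) holds at nearby interior points of the cone. On this cone the matrix of $\ell$ is block triangular. Its diagonal blocks are the identity and the intersection matrix of $\cQ$ with $\cP$, whose determinant is $2^{2g-3}$ by \eqref{inter}. Now (2) follows from \eqref{thurston}.
\end{proof}

\subsection{Real connections do not concentrate on thin sets}

Extend $h$ from the scheme $W_0$ to regular maps on the members of an affine cover of $W$, and glue the extensions by a partition of unity. This gives a smooth map $H\colon W\to B$ extending $h$. Locally, $H$ is a holomorphic map plus $\lambda$ times a smooth map. For a compact set $K\subset W$ and $\lambda>0$, let $\nu^K_\lambda$ be the image under $H$ of $\lambda^{2n}$ times the counting measure on the real points of $K\cap W_\lambda$.

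For projective connections, statements like the first assertion below appear in \cite{Fa,Tan}.

\begin{proposition}\label{thin}
The real points of $\Lambda$ form a closed discrete set. For each $K$, the measures $\nu_\lambda^K$ have bounded mass as $\lambda\to0$, and each of their weak limits vanishes on thin sets.
\end{proposition}

\begin{proof}
A bar over a space denotes the conjugate complex structure, and $dd^c=\frac{\sqrt{-1}}{\pi}\partial\overline\partial$. We use Stokes' theorem on analytic spaces and the basic properties of Lelong numbers \cite[Chapter III]{De}. Put $N=2n$.

\emph{Step 1: the setting.} Choose $L$ with $|H|<L$ on $K$, and a relatively compact open set $\Omega\subset W$ containing $K$ and the compact set $W_0\cap\{|h|\leq10L\}$. Put $\Omega_\lambda=\Omega\cap W_\lambda\cap\{|H|<9L\}$ and
\[
Y_\lambda=\Omega_\lambda\times\overline{\Omega_\lambda},\qquad \mathbb B=\{(q,q')\in B\times\overline B\mid |q|,|q'|<9L\}.
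\]
For small $\lambda>0$ we have $|H|>9L$ on $\partial\Omega\cap W_\lambda$, so the map $\bH=(H,H)\colon Y_\lambda\to\mathbb B$ is proper. The space $Y_\lambda$ has pure dimension $N$. Each real point $z\in\Omega_\lambda$ gives a zero $(z,z)$ of the holomorphic map
\[
G(z,z')=\bigl(t_\gamma(z)-\overline{t_\gamma(z')}\bigr)_{\gamma\in S}.
\]
By Lemma \ref{size} and Proposition \ref{separate}, there is $A$ such that $|G|\leq\exp(A/\lambda)$ on $Y_\lambda$, and
\begin{equation}\label{tube}
H(z)-H(z')\longrightarrow0\quad\text{uniformly on }T_\lambda=\{|G|\leq\exp(-A/\lambda)\}\subset Y_\lambda .
\end{equation}

Let $\omega$ denote the Fubini--Study form of a locally closed projective embedding of $W$, and also the product form on $W\times\overline W$. For each smooth function $f$ on $B\times\overline B$, the local form of $H$ gives
\begin{equation}\label{almost}
dd^c(f\circ\bH)=\bH^*dd^cf+O(\lambda)
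\end{equation}
on $Y_\lambda$ and on its analytic subsets, the error being measured by $\omega$. On the right side, $\bH$ may be replaced locally by a holomorphic map.

\emph{Step 2: plurisubharmonic weights.} The variety $W\setminus W_0$ is affine by Proposition \ref{affine}. So $\cO(-1)$ is generated on it by finitely many algebraic sections $s_j$. With the Fubini--Study norm, $p=\frac12\log\sum|s_j|^2$ is smooth and satisfies $dd^cp\geq\omega$. The function $\sum|s_j|^2$ is positive, continuous and semialgebraic on $W\setminus W_0$. Hence $|p|\leq C\log(1/\lambda)$ on $\Omega_\lambda$ for small $\lambda$, by the \L ojasiewicz inequality.

Fix $q_0\in B$ with $|q_0|\leq L$, and $0<r\leq L$. The function
\[
f(q,q')=3-r^{-2}\re\langle q-q_0,\,q'-q_0\rangle
\]
is pluriharmonic on $B\times\overline B$. By \eqref{almost}, for a large constant $C$ the function
\[
f_\lambda=f\circ\bH+C\lambda\,(p(z)+p(z'))
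\]
is plurisubharmonic on $Y_\lambda$. By \eqref{tube}, it equals $3-r^{-2}|H(z)-q_0|^2+o(1)$ on $T_\lambda$. Let $\psi=\vartheta\circ f_\lambda$, where $\vartheta$ is a fixed smooth convex function vanishing on $(-\infty,0]$, with $\vartheta(1)=1$. Then $\psi\geq0$ is plurisubharmonic. Write $B_r$ for the closed ball of radius $r$ around $q_0$. For small $\lambda$, on $T_\lambda$ we have
\begin{equation}\label{weight}
\psi\leq\vartheta(4),\qquad \psi\geq1\ \text{ if }H(z)\in B_r,\qquad f_\lambda<0\ \text{ if }\bH\notin B_{2r}\times B_{2r}.
\end{equation}
In particular, $T_\lambda\cap\{f_\lambda\geq0\}$ is compact.

\emph{Step 3: discreteness.} Take an irreducible component of $G^{-1}(0)\subset Y_\lambda$ on which $f_\lambda$ is somewhere positive. Then $f_\lambda$ attains its maximum on it, so $f_\lambda$ is constant on it, and the component is compact. Since it lies in an affine variety, it is a point. Taking $q_0=0$ and $r=L$, we see that for small $\lambda$ all the zeros of $G$ in $K\times K$ are isolated.

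Now consider the zero set of $G$ in all of $\Lambda\times\overline\Lambda$. A component of positive dimension would be noncompact. It would contain points $(y,y')$ with $\|y\|=\|y'\|=R$ arbitrarily large. By Lemma \ref{size}, the points $R^{-1}\cdot y$ and $R^{-1}\cdot y'$ lie in a fixed compact set, and the previous paragraph gives a contradiction. This proves the first assertion.

\emph{Step 4: comparison of masses.} Let $\varkappa$ be a smooth convex function with $\varkappa(x)=x$ for $x\geq0$ and $\varkappa(x)=-1$ for $x\leq-2$. The functions
\[
u_a=\lambda\bigl(\varkappa(\log|G|+a)-a\bigr)
\]
are smooth and plurisubharmonic, and decrease to $\lambda\log|G|$ as $a\to\infty$. Put $u=u_{A/\lambda}$, so that $|u|\leq A+1$. For $a\geq A/\lambda$, the difference $u_a-u\leq0$ is supported in $T_\lambda$. Its support meets that of $\psi$ in a compact set, so integration by parts gives
\[
\int_{T_\lambda}\psi\,\bigl((dd^cu_a)^N-(dd^cu)^N\bigr)
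=\int(u_a-u)\,dd^c\psi\wedge\sum_{k=0}^{N-1}(dd^cu_a)^k\wedge(dd^cu)^{N-1-k}\leq0 .
\]
Near an isolated zero of $G$, the measures $(dd^cu_a)^N$ converge to $\lambda^N(dd^c\log|G|)^N$, which has mass at least $\lambda^N$ at that zero. With \eqref{weight}, we obtain for small $\lambda$
\begin{equation}\label{compare}
\nu_\lambda^K(B_r)\leq\vartheta(4)\,\mu_\lambda(B_{2r}\times B_{2r}),\qquad\text{where }\ \mu_\lambda=\bH_*\bigl((dd^cu)^N\bigr).
\end{equation}
The measure $\mu_\lambda$ does not depend on $q_0$ or $r$.

\emph{Step 5: the limits of $\mu_\lambda$.} We adapt the argument of Chern, Levine and Nirenberg. By the Poincar\'e--Lelong formula, the currents $[W_\lambda]$ converge to $[W_0]$, so the volume of $Y_\lambda$ is bounded. Integrating by parts against cut-off functions $\chi\circ\bH$, and using $|u|\leq A+1$, we find by induction on $k$ that $(dd^cu)^k\wedge\omega^{N-k}$ has bounded mass over each compact subset of $\mathbb B$. By \eqref{compare} with $q_0=0$ and $r=L$, the mass of $\nu^K_\lambda$ is bounded.

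Let $\omega_0=dd^c(|q|^2+|q'|^2)$. By \eqref{almost}, the closed form $\beta=dd^c|\bH|^2+C\lambda\omega$ is positive for large $C$. Take a sequence $\lambda\to0$ along which $\nu_\lambda^K$ converges to a measure $\nu$. After passing to a subsequence, the measures $\bH_*((dd^cu)^k\wedge\beta^{N-k})$ converge to measures $m_k$ on $\mathbb B$. Here $m_N=\lim\mu_\lambda$ and $m_0=\delta(E)^2\omega_0^N$. Let $f$ and $f_1\geq0$ be smooth functions with compact support in $\mathbb B$ such that $dd^cf\leq f_1\omega_0$. Moving one $dd^c$ from the nonnegative function $u+A+1$ to $f\circ\bH$, and using \eqref{almost} and the mass bounds, we get
\begin{equation}\label{cln}
\int f\,dm_k\leq(2A+2)\int f_1\,dm_{k-1}.
\end{equation}

Let $P\not\equiv0$ be holomorphic on a ball in $\mathbb B$, with $|P|\leq\frac12$. For small $\eta>0$ put $\varphi=(-\log(|P|^2+\eta))^{1/2}$. Then $dd^c(\varphi^2)\leq0$, that is, $\varphi\,dd^c\varphi\leq-d\varphi\wedge d^c\varphi$. For a cut-off function $\chi$ on the ball, the Cauchy--Schwarz inequality gives
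\[
dd^c(\chi^2\varphi)\leq\varphi\,\bigl(4\,d\chi\wedge d^c\chi+dd^c(\chi^2)\bigr)\leq C\chi_1^2\varphi\,\omega_0 ,
\]
where $\chi_1$ is a cut-off function equal to $1$ on the support of $\chi$, and $C$ does not depend on $\eta$. Applying \eqref{cln} $N$ times, we bound $\int\chi^2\varphi\,dm_N$ by a constant times the Lebesgue integral of $\varphi$ over a compact set. This stays bounded as $\eta\to0$. Hence $m_N\{P=0\}=0$.

\emph{Step 6: conclusion.} Let $Z\subset\{|q|\leq L\}$ be a compact subset of the zero set of a nonzero real analytic function on a ball. This function extends holomorphically from the diagonal to a neighborhood in $B\times\overline B$. So the diagonal copy of $Z$ is $m_N$--null by Step 5. Cover $Z$ by open balls of radius $r$ whose centers lie in $Z$ and are at least $r$ apart. The doubled balls overlap a bounded number of times, independently of $r$. By the limit of \eqref{compare}, $\nu(Z)$ is at most a constant times the $m_N$--measure of the $4r$--neighborhood of the diagonal copy of $Z$. Letting $r\to0$ gives $\nu(Z)=0$. The part of a thin set in the support of $\nu$ is covered by countably many such $Z$.
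\end{proof}

\section{Counting flat irreducible $\SL(2,\R)$--connections}\label{sec:main}

We first evaluate $\delta(E)$ in two cases. A bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field. Such a bundle is stable, so it has connections and all of them are irreducible. The trivial bundle has the irreducible connection $d+\left(\begin{smallmatrix}0&\alpha\\ \beta&0\end{smallmatrix}\right)$, where $\alpha,\beta$ are linearly independent holomorphic $1$--forms. Indeed, an invariant line subbundle would have degree zero, and so it would be constant.

\begin{proposition}\label{degree}
If $E$ is very stable, then $\delta(E)=2^{3g-3}$. If the kernel of ${\rm Sym}^2H^0(K_\Sigma)\to B$ contains no nonzero tensor of rank at most three, then \eqref{catalan} holds. This condition is satisfied by a general surface of any genus, and by every surface of genus two.
\end{proposition}

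\begin{proof}
Let $\nabla^0$ be any connection on $E$ in the first case, and $\nabla^0=d$ in the second. Consider the cone $V=H^0(\End_0(E)\otimes K_\Sigma)\git\Aut(E)$. In both cases the hypothesis says that $\det\colon V\to B$ vanishes only at the vertex, so this map is finite. The morphism
\[
\C\times V\longrightarrow W,\qquad(\lambda,\phi)\longmapsto(E,\lambda\nabla^0+\phi)
\]
is birational. We check that it is proper. Suppose that the images of $(\lambda_j,\phi_j)$ converge while $\phi_j\to\infty$. Since $\det$ is finite, $\lambda_j\neq0$ for large $j$. Along a subsequence, choose $\tau_j\to0$ such that $\tau_j\phi_j$ has a limit other than the vertex. By Lemma \ref{size}, the connections $y_j=\nabla^0+\phi_j/\lambda_j$ satisfy $c/|\tau_j\lambda_j|\leq1+\|y_j\|\leq C/|\lambda_j|$, a contradiction.

It follows that $\delta(E)$ is the degree of $\det\colon V\to B$. In the first case this map is given by $n$ quadrics on $\C^n$, and its degree is $2^n$. In the second case, Weyl's integration formula gives the Hilbert series of $V$:
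\[
P(t)=\frac1{2\pi}\int_{-\pi}^\pi\frac{(1-\cos\theta)\,d\theta}{(1-t)^g\,(1-2t\cos\theta+t^2)^g}.
\]
The degree is $\lim_{t\to1}(1-t^2)^nP(t)$. The substitution $\theta=(1-t)s$ shows that it equals
\[
\frac{2^{3g-3}}{4\pi}\int_\R\frac{s^2\,ds}{(1+s^2)^g}=\frac{2^{g-2}}{g-1}\binom{2g-4}{g-2}.
\]

A nonzero tensor of rank at most two is a product, so it is not in the kernel. This settles genus two. A relation $a^2+bc=0$ of rank three has the form $a=s_1s_2u$, $b=s_1^2u$, $c=-s_2^2u$, where $s_1,s_2$ are independent sections of a line bundle $L$ and $0\neq u\in H^0(K_\Sigma L^{-2})$. Then $s_1\otimes s_2u-s_2\otimes s_1u$ lies in the kernel of $H^0(L)\otimes H^0(K_\Sigma L^{-1})\to H^0(K_\Sigma)$. On a general surface this map is injective for every $L$ \cite{Gi}.
\end{proof}

\begin{theorem}\label{Main}
Let $\Sigma$ be any compact connected Riemann surface of genus $g\geq2$. Let $E$ be a holomorphic bundle of rank two on $\Sigma$ that has an irreducible holomorphic $\SL(2,\C)$--connection, for example $E=\cO_\Sigma^{\oplus2}$. Then for each integer $e$ with $|e|\leq g-1$, the number $N_e(E,R)$ is finite for all $R$, and
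\[
\lim_{R\to\infty}\frac{N_e(E,R)}{R^{6g-6}}=\delta(E)\binom{4g-4}{2g-2+2e}\frac{v_S}{\pi^{6g-6}} .
\]
The limit is finite and positive. In particular, $E$ has infinitely many pairwise nonisomorphic irreducible holomorphic connections with monodromy in $\SL(2,\R)$ and Euler number $e$.
\end{theorem}

\begin{proof}
Each class counted by $N_e(E,R)$ gives a real point of $\Lambda$, and each point arises at most twice. So finiteness follows from Proposition \ref{thin}. By the same proposition and Lemma \ref{size}, the number of real points with $R/2\leq\|y\|\leq R$ is $O(R^{2n})$. Summing over dyadic intervals gives
\begin{equation}\label{upper}
N_e(E,R)=O(R^{2n}).
\end{equation}

Fix $0<\epsilon<1$, put $\lambda=1/R$, and let $K\subset W$ be a compact set containing the points \eqref{shell}. Let $\nu_R$ be the measure on $B$ which has a mass $R^{-2n}$ at $H(\lambda\cdot[\rho])$ for each class $\rho$ counted by $N_e(E,R)$ with $\|\rho\|>\epsilon R$. Then $\nu_R\leq2\nu_\lambda^K$. Let $\nu$ be any weak limit of the $\nu_R$. Let $\mathfrak m$ be the pullback of $\Th$ by $q\mapsto F_q$. We shall prove that
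\begin{equation}\label{limitmeasure}
\nu=\frac{\delta(E)}{\pi^{2n}}\binom{4g-4}{2g-2+2e}\,\mathfrak m|_{D_\epsilon},\qquad
D_\epsilon=\{q\mid\epsilon<\max_{\gamma\in S}i(F_q,\gamma)\leq1\}.
\end{equation}

By Lemmas \ref{transverse} and \ref{chart}, each generic differential lies in a ball on which, for a suitable choice of generators, the conclusions of Lemma \ref{chart} hold for $F_q$, and each $\gamma\in\cP\cup\cQ\cup S$ has a fixed $q$--transverse representative. Put $Z=(Z_\gamma)_{\gamma\in\cP\cup\cQ}$. By \eqref{period} and Lemma \ref{chart}, the real analytic map $\re Z$ is an open embedding of this ball. Its Jacobian $J$ is not identically zero, and
\begin{equation}\label{jacobian}
|J|\,dq=2^{4g-6}\,\mathfrak m ,
\end{equation}
where $dq$ is Lebesgue measure. Since $Z$ is holomorphic, the differentials of $\im Z$ and $\re Z$ differ by composition with multiplication by $-\sqrt{-1}$. So $J$ is also the Jacobian of $\im Z$.

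Cover the generic differentials by countably many such balls. In each ball, keep the points of $B^\circ$ at which $J\neq0$ and $\re Z_\gamma\notin\{\epsilon,1\}$ for all $\gamma\in S$. The points kept form an open set. Its complement is thin, and so it is $\nu$--null by Proposition \ref{thin}. The complement is also $\mathfrak m$--null, by \eqref{jacobian} and because $\mathfrak m$--almost every differential is generic. So it suffices to prove \eqref{limitmeasure} near a point $q_0$ that we have kept.

Apply Lemma \ref{sheets} at $q_0$. For small $\lambda$, the points of $K\cap W_\lambda$ at which $H$ is close to $q_0$ lie on the $\delta(E)$ sheets $s_\lambda$, by compactness of $K$. Fix one sheet and a small ball $U$ around $q_0$. Then $H(s_\lambda(q))\to q$, and Lemma \ref{wkb} gives
\begin{equation}\label{growth}
\lambda\log|t_\gamma(s_\lambda(q))|\longrightarrow\re Z_\gamma(q)\qquad(\gamma\in\cP\cup\cQ\cup S),
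\end{equation}
uniformly on $U$. So for small $\lambda$, the condition $\epsilon R<\|\rho\|\leq R$ holds on all of $s_\lambda(U)$ if $q_0\in D_\epsilon$, and nowhere on it otherwise. By \eqref{growth} and Lemma \ref{chart}(1), the characters of $s_\lambda(U)$ form a connected admissible set, and Proposition \ref{criterion} applies to it.

The functions $t_\gamma\circ s_\lambda$ in \eqref{growth} are holomorphic and have no zero on $U$. The real parts of their logarithms, multiplied by $\lambda$, converge uniformly. Hence, after subtracting constants, the maps
\[
q\longmapsto\bigl(\lambda\arg t_\gamma(s_\lambda(q))\bigr)_{\gamma\in\cP\cup\cQ}
\]
converge to $\im Z$ locally in the $C^1$ topology. As $J(q_0)\neq0$, they are diffeomorphisms onto their images on a smaller ball. The points at which the $2n$ traces are real with a given sign vector $\varepsilon$ form the preimage of a translate of the lattice $2\pi\lambda\Z^{2n}$. So $\lambda^{2n}$ times their counting measure converges to
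\[
(2\pi)^{-2n}|J|\,dq=2^{-2g}\pi^{-2n}\,\mathfrak m .
\]
By Lemma \ref{sheets}, all these points are connections on $E$. By \eqref{binomial}, the sign vectors together contribute $2^{2g}\binom{4g-4}{2g-2+2e}$ times this measure to the count of real classes with Euler number $e$. Summing over the $\delta(E)$ sheets proves \eqref{limitmeasure}.

The measures $\nu_R$ have bounded mass and are supported in a fixed compact set. Hence their total masses converge to the mass of the right side of \eqref{limitmeasure}. We have $\mathfrak m(D_\epsilon)\to v_S$ as $\epsilon\to0$, and by \eqref{upper} the omitted classes contribute $O(\epsilon^{2n})$. This gives the stated limit, which is finite by \eqref{upper}. It is positive by Proposition \ref{positive}, and because the dilates of the set defining $v_S$ exhaust $\MF$.
\end{proof}

\end{document}
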